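\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\CPB}{\overline{\mathbb{C}P^2}}
\newcommand{\Hy}{\mathbb{H}^4}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Jac}{Jac}

\title{Einstein metrics and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm can decide whether a closed smooth $4$--manifold admits an Einstein metric. In fact, no effective list of obstructions can account for all the $4$--manifolds without such a metric. The problem remains unsolvable if one may change the smooth structure, pass to finite covers, or settle for a metric of pinched Ricci curvature. The proof rests on an extension of the sharp volume estimate of Besson, Courtois and Gallot to manifolds which need not dominate any hyperbolic manifold.
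\end{abstract}

The basic question about Einstein metrics asks which closed manifolds carry one~\cite{besse}. Up to dimension three it is answered by uniformisation and geometrisation, and the answer can be computed from a triangulation, see~\cite{kuperberg}. From dimension five on, no closed manifold is known not to be Einstein. Dimension four has a growing list of necessary conditions. The oldest is the Hitchin--Thorpe inequality~\cite{hitchin}
\begin{equation}\label{eq:HT}
2e(X)-3|\sigma(X)|\ \geq\ 0
\end{equation}
between the Euler characteristic and the signature. It has been strengthened using simplicial volume~\cite{gromov}, maps to hyperbolic manifolds~\cite{samb} and volume entropy~\cite{entropies}. LeBrun~\cite{lebrun} found obstructions in Seiberg--Witten theory, and Kotschick~\cite{kot} used them to show that the answer depends on the smooth structure for infinitely many homeomorphism types. The supply of examples has grown as well, most recently through the positive Einstein metrics of~\cite{BL,CS,LS,ozuch}. One may hope that obstructions and constructions will eventually meet in a usable characterisation of Einstein $4$--manifolds.

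We shall show that there is no such characterisation. \emph{No algorithm decides whether a closed smooth $4$--manifold admits an Einstein metric, and no algorithm lists all those which do not.} This holds even among manifolds with a fixed cohomology ring for which \eqref{eq:HT} is strict. We shall also prove that one cannot decide whether a given manifold is homeomorphic to an Einstein manifold, nor whether the existence of an Einstein metric on it depends on the smooth structure.

Markov~\cite{markov} showed that the diffeomorphism problem for $4$--manifolds is unsolvable, by constructing manifolds which are standard precisely when a certain group is trivial. This does not settle our question, since Einstein manifolds can have complicated fundamental groups. We need a family in which the non-triviality of the group forces an obstruction. That obstruction cannot be a computable one, or it would decide whether the group is trivial. Nor can it be a map of non-zero degree to a hyperbolic manifold, which would produce a finite quotient of the group, and finite quotients can be found by searching. Our obstruction comes from a hyperbolic lattice which lies inside the fundamental group, but need not be a quotient of it. It keeps the sharp constant of the hyperbolic case, and this is what allows the standard member of the family to be Einstein.

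Undecidability was brought into the study of Einstein metrics by Nabutovsky~\cite{nab}. Nabutovsky and Weinberger~\cite{NW} combined it with hyperbolic lattices and simplicial volume to study Riemannian functionals in dimensions at least five. Our groups are in the spirit of theirs.

\section{Amalgams as obstructions}

Throughout, manifolds are closed, connected, oriented, smooth and of dimension four. For a metric $g$ on $X$ we write $h(g)$ for the exponential growth rate of the volume of balls in the universal cover $\widetilde X$. By Bishop's theorem, $h(g)\leq3$ if $\Ric\geq-3g$, and $h(g)=0$ if $\Ric\geq0$.

Let $\Gamma$ be a cocompact discrete group of orientation-preserving isometries of $\Hy$, possibly with torsion, and put $O=\Hy/\Gamma$. Choose points $o_1,\dots,o_t\in\Hy$, with $t\geq1$, in distinct $\Gamma$--orbits, and let $C_j\subset\Gamma$ be the finite stabiliser of $o_j$. Given countable groups $G_j$ containing $C_j$, we amalgamate each $G_j$ with $\Gamma$ along $C_j$ to obtain
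\begin{equation}\label{eq:amalgam}
\Pi=\bigl(\cdots(\Gamma*_{C_1}G_1)\cdots\bigr)*_{C_t}G_t\ .
\end{equation}

This group acts on a tree of hyperbolic spaces. Start from $\Pi\times_\Gamma\Hy$, which consists of one copy of $\Hy$ for each coset of $\Gamma$. For each $j$, identify the points $\gamma o_j$ as $\gamma$ runs through a coset of $G_j$. We denote the resulting length space by $Y$, and call the copies of $\Hy$ its \emph{sheets} and the points $\gamma o_j$ its \emph{nodes}. The incidence graph of sheets and nodes is the Bass--Serre tree of \eqref{eq:amalgam}, and the distance between distinct nodes has a positive lower bound. Hence $Y$ is a complete CAT$(-1)$ space, compare~\cite[Chapter II.11]{BH}. It need not be locally compact. The group $\Pi$ acts by isometries, and $Y/\Pi=O$.

Now let $\varphi\colon\pi_1(X)\to\Pi$ be a homomorphism. As $Y$ is contractible, there is a $\varphi$--equivariant map $\widetilde X\to Y$, unique up to equivariant homotopy. It descends to a map $X\to O$. The space $O$ is an oriented pseudomanifold, so this map has a degree, which we denote by $\deg\varphi$. We set
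\[
\vol(\varphi)=|\deg\varphi|\cdot\vol(O)\ .
\]
Up to homotopy the map $X\to O$ factors through $B\Pi$, so $\deg\varphi$ depends only on the class $\varphi_*[X]\in H_4(\Pi;\Z)$.

We shall need the following piece of linear algebra.

\begin{prop}[{\cite[Appendix B]{BCG}}]\label{p:det}
Let $A$ be a positive semidefinite symmetric $4\times4$ matrix of trace one such that $I-A$ is positive definite. Then
\[
(\det A)^{1/2}\leq\tfrac{16}{81}\det(I-A)\ .
\]
\end{prop}

With its help we prove a version of the theorem of Besson, Courtois and Gallot.

\begin{thm}\label{t:entropy}
For every homomorphism $\varphi\colon\pi_1(X)\to\Pi$ and every metric $g$ on $X$,
\[
h(g)^4\vol(X,g)\ \geq\ 81\vol(\varphi)\ .
\]
\end{thm}

\begin{proof}
Fix $c>h(g)$, $\eta>0$, and base points $x_0\in\widetilde X$ and $y_0\in Y$. Let $\rho$ be a smooth function on $\widetilde X$ with $|\rho-d(x_0,\cdot)|\leq1$ and $|d\rho|\leq1+\eta$. There are countably many nodes, so we can give each node $z$ a weight $\nu(z)>0$ with $\sum\nu(z)(1+d(y_0,z))<\infty$. For a pair $i=(\gamma,z)$, where $\gamma\in\pi_1(X)$ and $z$ is a node, put
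\[
\rho_i(x)=\rho(\gamma^{-1}x)\ ,\qquad m_i(x)=\nu(z)\,e^{-c\rho_i(x)}\ ,\qquad z_i=\varphi(\gamma)z\ .
\]
For $x\in\widetilde X$ define a function on $Y$ by
\[
B_x(y)=\sum_i m_i(x)\,d(y,z_i)\ .
\]
The distance $d(y_0,\varphi(\gamma)y_0)$ grows at most linearly with $d(x_0,\gamma x_0)$, and $c>h(g)$. Therefore this series converges, as does the total weight $m(x)=\sum m_i(x)$. Since $|d\log m_i|\leq c(1+\eta)$, the functions $B_{x'}$ converge to $B_x$ uniformly on bounded sets as $x'\to x$. Note that $B_{\gamma x}(\varphi(\gamma)y)=B_x(y)$.

We first show that $B_x$ has a unique minimum. It is convex and continuous, and its sublevel sets are bounded. In a complete CAT$(0)$ space a nested sequence of non-empty bounded closed convex sets has a common point, so the infimum is attained. For a sheet $Q$ and a node $z$, let $p_Q(z)$ be the node of $Q$ nearest to $z$. Then
\begin{equation}\label{eq:gate}
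d(y,z)=d(y,p_Q(z))+d(p_Q(z),z)\qquad\text{for all }y\in Q\ .
\end{equation}
Every node of $Q$ occurs among the $z_i$, and these nodes do not lie on one geodesic. Thus $B_x$ is strictly convex along every geodesic in $Q$. Every non-trivial segment in $Y$ has a non-trivial subsegment in some sheet, so the minimum is attained at a single point $F(x)$. The map $F\colon\widetilde X\to Y$ is $\varphi$--equivariant.

Next we check that $F$ is continuous. Let $y=F(x)$. We claim that for all small $r>0$ the infimum of $B_x$ on the sphere of radius $r$ about $y$ is strictly larger than $B_x(y)$. If $y$ is not a node, the sphere is compact and this is clear. If $y$ is a node, the sphere is a union of compact spheres, one in each component of $Y\setminus\{y\}$. For all but finitely many components, the points $z_i$ in that component have total weight less than $\frac14m(x)$. Moving a distance $r$ from $y$ into such a component increases the distance to all other $z_i$ by exactly $r$, and so increases $B_x$ by at least $\frac12r\,m(x)$. This proves the claim. The same strict inequality then holds for $B_{x'}$ when $x'$ is close to $x$, and convexity gives $d(F(x'),y)<r$.

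Now suppose that $y=F(x)$ is not a node, and let $Q$ be the sheet containing it. By \eqref{eq:gate}, the functions $d(\cdot,z_i)$ are smooth near $y$, with derivatives bounded independently of $i$. Let $u_i$ be their gradients, which are unit vectors. Near $x$, the map $F$ is characterised by the equation
\begin{equation}\label{eq:critical}
\sum_i m_i(x)\,u_i(F(x))=0\ .
\end{equation}
Put $\mu_i=m_i(x)/m(x)$ and
\[
A=\sum_i\mu_i\,u_i\otimes u_i\ ,\qquad A'=\sum_i\mu_i\,d\rho_i\otimes d\rho_i\ .
\]
The traces of $A$ and $A'$ are $1$ and at most $(1+\eta)^2$. The Hessian of $B_x/m(x)$ at $y$ is
\[
K=\sum_i\mu_i\coth d(y,p_Q(z_i))\cdot(I-u_i\otimes u_i)\ \geq\ I-A\ ,
\]
and $I-A$ is positive definite because the $u_i$ are not all parallel. By the implicit function theorem, $F$ is of class $C^1$ near $x$. Differentiating \eqref{eq:critical} gives
\[
K\circ dF=c\sum_i\mu_i\,u_i\otimes d\rho_i\ .
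\]
We take determinants and apply the Cauchy--Binet formula and the Cauchy--Schwarz inequality:
\[
\det(I-A)\,|\Jac F|\ \leq\ c^4(\det A)^{1/2}(\det A')^{1/2}\ \leq\ \frac{c^4(1+\eta)^4}{16}\,(\det A)^{1/2}\ .
\]
Proposition~\ref{p:det} now yields
\begin{equation}\label{eq:jac}
|\Jac F|\leq\frac{c^4(1+\eta)^4}{81}\ .
\end{equation}

Finally, let $O_0\subset O$ be the complement of the singular locus and of the images of the $o_j$. It is open and has full measure. The continuous map $X\to O$ induced by $F$ has degree $\deg\varphi$. Over $O_0$ it is of class $C^1$ and satisfies \eqref{eq:jac}. By Sard's theorem almost every point of $O_0$ is a regular value, and so has at least $|\deg\varphi|$ preimages. The area formula gives
\[
|\deg\varphi|\vol(O)\leq\frac{c^4(1+\eta)^4}{81}\vol(X,g)\ .
\]
Let $c\to h(g)$ and $\eta\to0$.
\end{proof}

For a torsion-free lattice $\Pi=\Gamma$ this is the inequality of~\cite{BCG}, and the Jacobian estimate above is theirs. Barycentres in singular spaces have been used before, for example in~\cite{storm}. What matters here is that nothing is required of the groups $G_j$ except that they contain the $C_j$.

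For $0\leq\varepsilon<\frac12$, we call a metric \emph{$\varepsilon$--pinched} if there is a constant $\lambda>0$ with $-\lambda g\leq\Ric\leq-(1-\varepsilon)\lambda g$. An Einstein metric either has $\Ric\geq0$, or is $\varepsilon$--pinched for every $\varepsilon$.

\begin{cor}\label{c:obstruction}
Suppose that $\deg\varphi\neq0$. Then $X$ has no metric with $\Ric\geq0$. If $X$ has an $\varepsilon$--pinched metric, then
\[
2e(X)-3|\sigma(X)|\ \geq\ (1-2\varepsilon)\,\frac{3}{2\pi^2}\vol(\varphi)\ .
\]
\end{cor}

\begin{proof}
Theorem~\ref{t:entropy} shows that $h(g)>0$ for all $g$, which excludes $\Ric\geq0$. Scale an $\varepsilon$--pinched metric so that $\lambda=3$. Then $h(g)\leq3$, whence $\vol(X,g)\geq\vol(\varphi)$. The scalar curvature and the trace-free Ricci tensor satisfy $s^2\geq144(1-\varepsilon)^2$ and $|\Ric_0|^2\leq9\varepsilon^2$. Hence
\begin{align*}
2e(X)\pm3\sigma(X)&=\frac1{4\pi^2}\int_X\Bigl(2|W_\pm|^2+\frac{s^2}{24}-\frac12|\Ric_0|^2\Bigr)\,d\mathrm{vol}_g\\
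&\geq\frac{6(1-2\varepsilon)}{4\pi^2}\vol(X,g)\ .\qedhere
\end{align*}
\end{proof}

For Einstein metrics and maps to hyperbolic manifolds, this is Sambusetti's obstruction~\cite{samb}. The constant is optimal, since a hyperbolic manifold $H$ has $\sigma(H)=0$ and
\begin{equation}\label{eq:GB}
2e(H)=\frac3{2\pi^2}\vol(H)\ .
\end{equation}

\section{Unsolvability of the existence problem}

A manifold is given to an algorithm as a combinatorial triangulation. In dimension four this determines the smooth structure up to diffeomorphism.

We fix a finitely presented group $U$ with unsolvable word problem. The words $w$ with $w=1$ in $U$ can be listed by an algorithm, and so those with $w\neq1$ cannot. We use three known results. The first is the Adian--Rabin construction, applied to the free product $U*\langle y\mid y^2\rangle$.

\begin{prop}[{\cite[Lemma 3.6]{miller}}]\label{p:AR}
There is an algorithm which assigns to each word $w$ in the generators of $U$ a finite presentation of a group $G_w$, with a distinguished generator $y$. The numbers of generators and of relators do not depend on $w$. If $w=1$ in $U$, then $G_w$ is trivial. If $w\neq1$, then $y$ has order two. In both cases $G_w$ is perfect.
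\end{prop}

Explicitly, let $x_1,x_2,\dots$ be the finitely many generators of the free product. One adds generators $\alpha,\beta,\kappa$ and the relations
\begin{align*}
\alpha^{-1}\beta\alpha&=\kappa^{-1}\beta^{-1}\kappa\beta\kappa\ ,&
\alpha^{-2}\beta^{-1}\alpha\beta\alpha^2&=\kappa^{-2}\beta^{-1}\kappa\beta\kappa^2\ ,\\
\alpha^{-3}[w,\beta]\alpha^3&=\kappa^{-3}\beta\kappa^3\ ,&
\alpha^{-3-i}x_i\beta\alpha^{3+i}&=\kappa^{-3-i}\beta\kappa^{3+i}\ .
\end{align*}
The cited lemma says that the free product embeds in $G_w$ if $w\neq1$, and that $G_w$ is trivial otherwise. Abelianising the relations shows that $G_w$ is perfect.

The second result concerns stabilisation. Write $S_j=j(\CP\#\CPB)$.

\begin{prop}[{\cite{wall}, see also \cite[Sections 5.2 and 9.1]{GS}}]\label{p:wall}
Let $X$ be simply connected.
\begin{itemize}
\item[(a)] If $X$ is not spin, then surgery on any framed circle in $X$ yields $X\#S_1$.
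\item[(b)] If $\sigma(X)=0$ and $b_2(X)=2m$, then $X\#S_c$ is diffeomorphic to $S_{c+m}$ for some $c\geq1$.
\end{itemize}
\end{prop}

The third provides hyperbolic manifolds whose fundamental groups have few generators.

\begin{prop}[\cite{JNW}]\label{p:JNW}
The group generated by the reflections in the facets of the compact right-angled $120$--cell in $\Hy$ has a subgroup of finite index which maps onto $\Z$ with finitely generated kernel.
\end{prop}

From now on $\Gamma$ is the orientation-preserving subgroup of this reflection group. The property in Proposition~\ref{p:JNW} passes to subgroups of finite index, so it holds for a torsion-free subgroup of finite index in $\Gamma$. The preimages of the subgroups $q\Z$ in that subgroup have a bounded number of generators, and their Euler characteristics grow linearly with $q$. Thus there are hyperbolic manifolds $H$ with $\pi_1(H)\subset\Gamma$ for which the ratio of the number of generators of $\pi_1(H)$ to $e(H)$ is as small as we like.

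Here is the family of manifolds announced in the introduction.

\begin{thm}\label{t:family}
For each $\delta\in(0,1]$ there is a $k_0$ with the following property. For all integers $k\geq k_0$ and $l\geq(1+\delta)k$, there is an algorithm which assigns to every word $w$ a manifold $M_w$ such that:
\begin{itemize}
\item[\bf1\rm)] $M_w$ has the integral cohomology ring of $k\CP\#l\CPB$,
\item[\bf2\rm)] if $w=1$ in $U$, then $M_w$ is diffeomorphic to $k\CP\#l\CPB$,
\item[\bf3\rm)] if $w\neq1$ in $U$, then no manifold homotopy equivalent to a finite cover of $M_w$ admits a metric which has $\Ric\geq0$ or is $\frac\delta{16}$--pinched. In particular, no such manifold admits an Einstein metric.
\end{itemize}
\end{thm}

\begin{proof}
We begin with the groups. Choose a point $o_j$ in the interior of each two-dimensional face of the $120$--cell. These points lie in distinct $\Gamma$--orbits. The stabiliser of $o_j$ in $\Gamma$ has order two, and is generated by the product $\tau_j$ of the reflections in the two facets through $o_j$. The $\tau_j$ generate $\Gamma$, because any two facets are joined by a chain of adjacent ones.

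Let $\Pi_w$ be the quotient of the free product of $\Gamma$ and one copy of $G_w$ for each $j$, obtained by identifying $\tau_j$ with the element $y$ of the $j$th copy. It has a computable presentation with $a$ generators and $b$ relators, where $a$ and $b$ do not depend on $w$. It is generated by the images of the copies of $G_w$. Hence it is always perfect, and it is trivial if $w=1$. If $w\neq1$, it is an amalgam of the form \eqref{eq:amalgam}.

Next we choose the constants. Take a hyperbolic manifold $H$ such that $\pi_1(H)\subset\Gamma$ has $r$ generators, with
\begin{equation}\label{eq:rank}
64\,r\leq\delta\,e(H)\ .
\end{equation}
Represent these generators by disjoint framed circles. Surgery on them gives a simply connected manifold $H'$ with signature zero and second Betti number
\[
2m=e(H)+2r-2\ .
\]
By Proposition~\ref{p:wall}(b) there is a $c\geq1$ with $H'\#S_c\cong S_{c+m}$. The right-hand side again contains $S_c$ as a summand, so the same $c$ serves for any number of copies of $H'$:
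\begin{equation}\label{eq:dissolve}
nH'\#S_c\cong S_{c+nm}\qquad\text{for all }n\ .
\end{equation}
For large $k$, define $n\geq1$ and $j_0$ by
\begin{equation}\label{eq:k}
k=b+c+n(m+r)+j_0\ ,\qquad0\leq j_0<m+r\ .
\end{equation}
None of these choices depends on $w$.

Now we construct $M_w$. Let
\[
N=nH\,\#\,a(S^1\times S^3)\ .
\]
Map $\pi_1(N)$ onto $\Pi_w$ by sending the generators of the summands $S^1\times S^3$ to the $a$ generators of $\Pi_w$, and by using $\pi_1(H)\subset\Gamma\to\Pi_w$ on each copy of $H$. The kernel is normally generated by $nr+b$ elements. These are the $b$ relators of $\Pi_w$, together with $nr$ words expressing the generators of the copies of $\pi_1(H)$ in terms of the generators of $\Gamma$. Represent them by disjoint circles, with any framings, and call these the \emph{relator circles}. Surgery on them gives a manifold $N_w$ with fundamental group $\Pi_w$. Set
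\[
M_w=N_w\,\#\,S_{nr+a+c+j_0}\,\#\,(l-k)\CPB\ .
\]
A triangulation of $M_w$ can be computed from a fixed triangulation of $N$ and the relators, just as in Markov's construction~\cite{markov,BHP}.

To prove 1), note that $\sigma(N_w)=0$, and that
\[
e(N_w)=n(e(H)-2)+2-2a+2(nr+b)\ .
\]
Together with \eqref{eq:k} this gives $e(M_w)=2+k+l$ and $\sigma(M_w)=k-l$. As $\Pi_w$ is perfect, the cohomology of $M_w$ is torsion-free and is concentrated in even degrees. The intersection form is odd and indefinite, and so is determined by its rank and signature.

For 2) we use Markov's device of performing two sets of surgeries in either order. In $N$ there are $nr+a$ \emph{generator circles}: the $r$ framed circles in each copy of $H$, and the circle $S^1\times\{\mathrm{pt}\}$ in each copy of $S^1\times S^3$. We may assume that they miss the relator circles. Perform surgery on both sets of circles in $N\#S_c$, and suppose that $w=1$. If we begin with the relator circles, we get $N_w\#S_c$, which is simply connected and not spin. If we begin with the generator circles, we get $nH'\#S_c$, which is also simply connected and not spin. In each case Proposition~\ref{p:wall}(a) describes the remaining surgeries. Therefore
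\[
N_w\#S_{c+nr+a}\ \cong\ nH'\#S_{c+nr+b}\ \cong\ S_{c+nm+nr+b}\ ,
\]
where the last step is \eqref{eq:dissolve}. By \eqref{eq:k}, $M_w$ is diffeomorphic to $S_k\#(l-k)\CPB=k\CP\#l\CPB$.

For 3), suppose that $w\neq1$, and let $\varphi$ be the identification of $\pi_1(M_w)$ with $\Pi_w$. Surgery on the relator circles is a bordism over $B\Pi_w$. Connected sums with simply connected manifolds, or with $S^1\times S^3$, do not change the image of the fundamental class in $H_4(\Pi_w)$. Hence $\varphi_*[M_w]$ is $n$ times the image of $[H]$. For $H$ itself, we can take the equivariant map $\Hy\to Y$ to be the inclusion of a sheet, and the induced map $H\to O$ is then the orbifold covering. Thus $\vol(\varphi)=n\vol(H)$, and \eqref{eq:GB} gives
\[
\frac3{2\pi^2}\vol(\varphi)=2n\,e(H)\ .
\]
By \eqref{eq:rank} we have $m+r<\frac12e(H)(1+\frac\delta{16})$. With \eqref{eq:k}, this shows that
\[
2n\,e(H)\geq\Bigl(4-\frac\delta4\Bigr)k-C\ ,
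\]
where $C$ is independent of $k$, $l$ and $w$. On the other hand,
\[
2e(M_w)-3|\sigma(M_w)|=4+5k-l\leq(4-\delta)k+4\ .
\]
Since $(1-\frac\delta8)(4-\frac\delta4)>4-\frac{3\delta}4$, we conclude that for all sufficiently large $k$
\begin{equation}\label{eq:violate}
2e(M_w)-3|\sigma(M_w)|\ <\ \Bigl(1-\frac\delta8\Bigr)\frac3{2\pi^2}\vol(\varphi)\ .
\end{equation}
Both sides of \eqref{eq:violate} are homotopy invariants, and both are multiplied by the degree when we pass to a finite cover. Now 3) follows from Corollary~\ref{c:obstruction} with $\varepsilon=\frac\delta{16}$.
\end{proof}

It remains to choose $k$ and $l$ so that the standard manifold is Einstein. For this we quote a recent theorem of Ozuch.

\begin{prop}[{\cite[Theorem 1.1]{ozuch}}]\label{p:ozuch}
For every $k\geq2$, the smooth manifold $k\CP\#(2k+1)\CPB$ admits an Einstein metric of positive scalar curvature.
\end{prop}

We can now prove our main result.

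\begin{thm}\label{t:main}
There is no algorithm which decides whether a closed oriented smooth $4$--manifold admits an Einstein metric. More precisely, for every sufficiently large $k$, among the manifolds with the cohomology ring of $k\CP\#(2k+1)\CPB$, no algorithm distinguishes those which admit an Einstein metric from those for which no manifold homotopy equivalent to a finite cover admits a metric that has $\Ric\geq0$ or is $\frac1{16}$--pinched.
\end{thm}

\begin{proof}
Apply Theorem~\ref{t:family} with $\delta=1$ and $l=2k+1$. If $w=1$, then $M_w$ is of the first kind, by Proposition~\ref{p:ozuch}. If $w\neq1$, it is of the second kind. An algorithm distinguishing the two would solve the word problem in $U$.
\end{proof}

These manifolds have $2e-3|\sigma|=3k+3$, so they are far from equality in \eqref{eq:HT}. The proof also shows that every effective theory of obstructions is incomplete.

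\begin{cor}\label{c:list}
No algorithm lists, up to diffeomorphism, all the closed $4$--manifolds without an Einstein metric and only those. If ZFC is consistent, then there is a triangulated closed $4$--manifold which has no Einstein metric, but for which this cannot be proved in ZFC.
\end{cor}

\begin{proof}
Two triangulations of the same smooth manifold have isomorphic subdivisions, and these can be found by searching. So a list as in the first statement would allow us to list the words $w$ for which $M_w$ is not Einstein. These are exactly the words with $w\neq1$, which cannot be listed.

For the second statement, list the words $w$ for which ZFC proves that $M_w$ has no Einstein metric. If $w=1$, then a finite computation shows that $M_w$ is diffeomorphic to $k\CP\#(2k+1)\CPB$, and ZFC proves that $M_w$ is Einstein. By consistency, our list therefore contains only words with $w\neq1$. It cannot contain all of them.
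\end{proof}

\begin{rem}
In Theorem~\ref{t:main} the two sides of the inequality in Corollary~\ref{c:obstruction}, taken with $\varepsilon=0$, have a ratio of about $3/4$. The argument would therefore fail with an estimate whose constant is far from optimal, such as the known ones in terms of simplicial volume~\cite{gromov,entropies}. For the same reason we need non-zero signature: our construction always gives $e(M_w)>n\,e(H)$.
\end{rem}

\section{Changing the smooth structure}

Kotschick's theorem~\cite{kot} suggests dividing smoothable topological $4$--manifolds into three classes, according to whether all, some but not all, or none of their smooth structures admit an Einstein metric. We now show that membership of the second class and of the third is undecidable. This does not use Proposition~\ref{p:ozuch}.

\begin{thm}\label{t:top}
For each of the following properties of a closed oriented smooth $4$--manifold $M$, there is no algorithm which decides whether $M$ has it:
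\begin{itemize}
\item[\bf1\rm)] $M$ is homeomorphic to an Einstein manifold,
\item[\bf2\rm)] $M$ is homeomorphic to an Einstein manifold of negative scalar curvature,
\item[\bf3\rm)] the topological manifold underlying $M$ has one smooth structure which admits an Einstein metric and another which does not.
\end{itemize}
\end{thm}

\begin{proof}
It is shown in the proof of~\cite[Theorem 1.3]{kot} that for all large $i$ there is a simply connected non-spin Horikawa surface $Z_i$, with $c_1^2=2i+4$ and holomorphic Euler characteristic $i+5$, which has two properties. It carries a K\"ahler--Einstein metric of negative scalar curvature, and it is homeomorphic to a smooth manifold with no Einstein metric. Its Betti numbers are
\[
b_2^+=2i+9\ ,\qquad b_2^-=8i+45\ .
\]
Fix a large $i$, and apply Theorem~\ref{t:family} with $\delta=1$, $k=2i+9$ and $l=8i+45$. If $w=1$, then $M_w$ is homeomorphic to $Z_i$ by Freedman's theorem~\cite{freedman}, and so has all three properties. If $w\neq1$, then no manifold homeomorphic to $M_w$ is Einstein, and $M_w$ has none of them.
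\end{proof}

Our method leaves several cases open. It says nothing when the manifold is known in advance to be simply connected, and it does not reach spin manifolds or manifolds of signature zero. It also gives no information in dimensions five and higher, where for all that is known the answer to the existence problem may always be yes.

\begin{thebibliography}{99}

\bibitem{besse}
A\,L Besse, \emph{Einstein Manifolds}, Springer (1987)

\bibitem{BCG}
G Besson, G Courtois, S Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995) 731--799

\bibitem{BHP}
W\,W Boone, W Haken, V Po\'enaru, \emph{On recursively unsolvable problems in topology and their classification}, in: Contributions to Mathematical Logic, North-Holland (1968) 37--74

\bibitem{BH}
M\,R Bridson, A Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer (1999)

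\bibitem{BL}
K Broder, R\,A Lafuente, \emph{$T^2$--invariant Einstein metrics on closed $4$--manifolds}, arXiv:2610.18219

\bibitem{CS}
A\,C-P Chu, D Stern, \emph{A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882

\bibitem{freedman}
M\,H Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982) 357--453

\bibitem{GS}
R\,E Gompf, A\,I Stipsicz, \emph{$4$--Manifolds and Kirby Calculus}, Amer. Math. Soc. (1999)

\bibitem{gromov}
M Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IHES 56 (1982) 5--99

\bibitem{hitchin}
N\,J Hitchin, \emph{Compact four-dimensional Einstein manifolds}, J. Differential Geom. 9 (1974) 435--441

\bibitem{JNW}
K Jankiewicz, S Norin, D\,T Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu 20 (2021) 957--987

\bibitem{kot}
D Kotschick, \emph{Einstein metrics and smooth structures}, Geom. Topol. 2 (1998) 1--10

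\bibitem{entropies}
D Kotschick, \emph{Entropies, volumes, and Einstein metrics}, in: Global Differential Geometry, Springer Proc. Math. 17 (2012) 39--54

\bibitem{kuperberg}
G Kuperberg, \emph{Algorithmic homeomorphism of $3$--manifolds as a corollary of geometrization}, Pacific J. Math. 301 (2019) 189--241

\bibitem{lebrun}
C LeBrun, \emph{Four-manifolds without Einstein metrics}, Math. Res. Lett. 3 (1996) 133--147

\bibitem{LS}
M Li, S Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425

\bibitem{markov}
A\,A Markov, \emph{The insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR 121 (1958) 218--220

\bibitem{miller}
C\,F Miller III, \emph{Decision problems for groups: survey and reflections}, in: Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. 23, Springer (1992) 1--59

\bibitem{nab}
A Nabutovsky, \emph{Einstein structures: existence versus uniqueness}, Geom. Funct. Anal. 5 (1995) 76--91

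\bibitem{NW}
A Nabutovsky, S Weinberger, \emph{Variational problems for Riemannian functionals and arithmetic groups}, Publ. Math. IHES 92 (2000) 5--62

\bibitem{ozuch}
T Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052

\bibitem{samb}
A Sambusetti, \emph{An obstruction to the existence of Einstein metrics on $4$--manifolds}, Math. Ann. 311 (1998) 533--547

\bibitem{storm}
P\,A Storm, \emph{The barycenter method on singular spaces}, Comment. Math. Helv. 82 (2007) 133--173

\bibitem{wall}
C\,T\,C Wall, \emph{On simply-connected $4$--manifolds}, J. London Math. Soc. 39 (1964) 141--149

\end{thebibliography}
\end{document}
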